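# Sampling Polytopes and Truncated Gaussians from a Cold Start in the Current Matrix Multiplication Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a uniform or log-linear distribution on a polytope with $m$ constraints can be sampled with polylogarithmically many matrix multiplications and $\widetilde O(m^{9/4})$ further arithmetic operations. The same holds for any Gaussian truncated by $m$ linear constraints in at most $m$ dimensions. No warm start or rounding is assumed, and the dependence on conditioning and accuracy is polylogarithmic. Since the best bound on the matrix multiplication exponent is $\omega\le 9/4$, this is the current matrix multiplication time. For $m=O(n)$ it saves a factor $n$ over the previous best bound, and it answers a question of Jiang and Chen. The main tools are a kinetic process that raises the mobility of individual constraints while it runs, and a procedure that learns a scale for each constraint from the force it exerts.

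## 1 Introduction

Posterior sampling in probit and tobit models with $N$ observations reduces to sampling a Gaussian vector conditioned on an orthant of $\mathbb R^N$. Jiang and Chen [JC24] developed regularized Dikin walks for this problem and asked whether it can be solved in fewer than $N^3$ operations. They also singled out the cost of a warm start as the main limitation of their bounds.

Behind their question is a gap between sampling and optimization. An untruncated Gaussian costs one matrix factorization, and a dense linear program costs about the same [CLS21]. The best polytope samplers need on the order of $m$ factorizations. We close this gap at the current value of $\omega$.

### 1.1 Problem Setup and Notations

Let $K=\{x\in\mathbb R^n: s(x)\ge0\}$, where $s_j(x)=a_j^\top x-b_j$ for $j\le m$. We call the constraints *walls*. We count real arithmetic operations, including $\exp$, $\log$, square roots and scalar uniform or Gaussian draws.

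The input comes with a size parameter $\Gamma$ and an accuracy $\varepsilon$. Put
$$\ell=\lceil C\log(m\Gamma/\varepsilon)\rceil,\qquad L=\ell^4,\qquad T=m^{1/4},\qquad R=T^2 .$$
The letters $C,c_0$ denote absolute constants and $\kappa$ denotes a fixed power of $L$. All three may change from line to line, and $\widetilde O$ hides a factor $\kappa$. By repeating constraints we assume that $T$ exceeds every $\kappa$ that occurs.

A quantity is *polynomial* if it is $e^{O(\ell)}$ and *negligible* if it is $e^{-\Omega(\ell^2)}$. We omit negligible errors and call a sample *exact* if its total variation error is negligible. All polytopes, scalings and potentials below have polynomial size parameters.

A law $\nu$ is *$q$-warm* for $\rho$ if $\nu\le e^q\rho$. It has *margin* $a$ if all slacks are at least $a$ on its support. A property holds for *$q$-typical* points if it holds outside a set of $\rho$-measure $e^{-10q}$. We write $\bar s_i$ for a mean slack, $\mathcal N$ for the standard Gaussian, and $\mathrm{Hub}(u)=\min(u^2,|u|)$.

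A *ridge model* is a law $\rho\propto \mathbf 1_{\{s\ge0\}}e^{-V}$ on a polytope with at most $Lm$ walls, where
$$V=c^\top x+\sum_i f_i(s_i)-\beta\sum_i\log(s_i+\varsigma_i).$$
Here the $f_i$ are convex and $C^1$, $0\le\beta\le1/T$, and $\varsigma_i\le\bar s_i$ is inverse polynomial. Let $\mathcal D(y,x)$ be the Bregman divergence of $\sum_if_i(s_i)$.

For a vector $\xi\ge0$ let $F_\rho(\xi)=-\log\rho(s\ge\xi)$. Let $\rho^\xi$ be the law obtained by replacing $s$ with $s-\xi$ in the indicator and in the logarithms, and let $F^+(\xi)$ be the resulting drop in the log-partition function. Both functions are convex by Prékopa's theorem, and
$$F_\rho\le F^+\le F_\rho+\beta L\,|\mathrm{supp}\,\xi| .$$

### 1.2 The Boosted Dynamics

Given a scaling of the walls, choose coordinates with $A^\top A=I$ and compute the projection $H=AA^\top$. The state consists of a position $x$, a momentum $\zeta_i$ for each wall, and mobilities $u_i$, initially $1$. Put
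$$n_i=\sqrt u\circ He_i,\qquad N_i=\max(1,|n_i|),\qquad B=\sum_i(u_i-1).$$

**Flow.** Between events, $\dot x=A^\top(\sqrt u\circ\zeta)$ and $\dot\zeta=-\sqrt u\circ Ac$. Thus $\dot s_i=\langle n_i,\zeta\rangle$.

**Jumps.** We add soft walls $\Phi=\sum_i\exp((a-s_i)/a_0-L)$, where $a_0\le a/3L$. A *term* $\psi(s_i)$ is a soft wall, a logarithm, or one of the $f_i$. The first two kinds have parameter $\theta=1$, and the $f_i$ share a parameter $\theta\ge1$.

Let $v=-\mathrm{sign}(\psi')\dot s_i/N_i$. The term fires at rate $|\psi'|N_i(\theta-v)_+$. It then moves $\zeta$ to $\zeta-\mathrm{sign}(\psi')\,y\,n_i$. The *impulse* $y$ grows from $0$ and stops with hazard $N_i\max(\theta,v)$, where $v$ is evaluated along the way.

**Boosts.** In *boosted mode*, at multiples of $e^{-L}$ we may pick a wall with $|\zeta_i|\ge T\sqrt{u_i}$, redraw $\zeta_i\sim\mathcal N$, and double $u_i$. We do so promptly enough that $|\zeta_i|\le5T\sqrt{u_i}$ always holds. In *plain mode* there are no boosts.

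A *run* draws $\zeta\sim\mathcal N$, evolves for an exponential time of mean $\tau$, and outputs $x+\varrho G$, where $G\sim\mathcal N$ and $\varrho=e^{-\ell^3}$.

### 1.3 Main Contributions

First, we sample every log-linear distribution on a polytope, and every truncated Gaussian, in $m^{9/4+o(1)}$ operations from a cold start, up to polylogarithmic factors.

Second, we prove entropy decay for the boosted dynamics when the displacement to the target is a short Euclidean vector plus a vector of small $\ell_1$ norm. The support of the second vector need not be known.

Third, we estimate the force on every wall, to additive accuracy $1/T$ in natural units, at the cost of polylogarithmically many runs of length $T$.

### 1.4 Paper Organization

Section 2 reviews earlier work. Section 3 states the results and the main lemmas. Section 4 analyzes the dynamics, Section 5 proves the theorems, and Section 6 lists open questions.

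## 2 Related Works

**Polytope samplers.** The Dikin walk was introduced in [KN12] and extended to non-uniform targets in [MV23, KV24, JC24]. Its weighted versions mix in $\widetilde O(n^2)$ steps from a warm start [CK26]. Gu, Shi, Tian and Yang [GSTY26] sample the uniform law from a cold start in $\widetilde O(m^2n^{\omega-1})$ operations. For $m=O(n)$ this is the best previous bound, and it equals $n^{13/4+o(1)}$ with $\omega\le9/4$ [OAI26a].

Liu, Peng, Stepin and Tang [LPST26] use reflected kinetic dynamics from a warm start. They follow [JLLV21] in drawing more samples as samples become cheaper, as we do in Lemma 3.

**Kinetic processes.** Our jumps are a variant of the velocity jump processes of [MRZ22]. Pairing momentum with a Brenier displacement to prove entropy decay is due to Lu [Lu26]; see also [MW26]. We use one Brenier map for a whole run, in coordinates from which the boosted motion has been removed.

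**Optimization.** Coordinatewise adaptation is familiar from AdaGrad [DHS11]. Delayed dense updates are central to [CLS21], and infrequent inspection of walls appears in [MV19].

## 3 Main Results

### 3.1 Polytopes and Truncated Gaussians

We write $m^\omega$ for the cost of multiplying, inverting or factoring $m\times m$ matrices.

**Theorem 1.** Let $\pi\propto\mathbf 1_Ke^{-c^\top x}$. Suppose that $|c|\le\Gamma$ and that we are given $x_0$ with $\mathbb B(x_0,1/\Gamma)\subseteq K\subseteq\mathbb B(x_0,\Gamma)$. Then $\pi$ can be sampled within total variation distance $\varepsilon$ in $\widetilde O(m^\omega+m^{9/4})$ expected operations.

**Theorem 2.** Let $\pi$ be $\mathcal N(\mu,\Sigma)$ conditioned on a possibly unbounded polyhedron $K$, and let $m$ bound both the dimension and the number of constraints. Suppose that, in the norm given by $\Sigma^{-1}$, we know a ball of radius $1/\Gamma$ inside $K$ and within distance $\Gamma$ of $\mu$. Then the conclusion of Theorem 1 holds.

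A probit posterior with $N$ observations, $p$ covariates and a Gaussian prior is a marginal of such a law. It can therefore be sampled in $(N+p)^{9/4+o(1)}$ operations, up to polylogarithmic factors.

### 3.2 Main Lemmas and Proof Outline

We use the following standard facts.

**Fact 1.**

(a) A nonnegative logconcave variable $s$ has comparable moments, and
$$\mathbb P(s\ge t\bar s)\le e^{1-t},\qquad \mathbb P(s\ge\bar s)\ge1/e,\qquad \mathbb P(s\le t\bar s)\le Ct .$$

(b) If $\rho\propto e^{-V}$ is logconcave on $\mathbb R^n$, then $\rho(V\ge\min V+2n+2t)\le e^{-t}$.

(c) For such $\rho$, the functional $\mathrm{KL}(\cdot\|\rho)$ is convex along Brenier interpolations. Moreover, $\mathrm{KL}(\nu\|\rho)$ is at least the mean Bregman divergence of $V$ from $x$ to $y$ under the Brenier coupling $x\sim\rho$, $y\sim\nu$.

(d) Suppose $\mathrm{KL}(\zeta\|\mathcal N)=k$. A $1$-Lipschitz function of $\zeta$ has mean within $\sqrt{2k}$ of its Gaussian mean. For symmetric $M$ with $\|M\|\le t/4$,
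$$\mathbb E\,\zeta^\top M\zeta\le\mathrm{tr}M+2\|M\|_F^2/t+tk .$$

We also use three recent theorems.

**Fact 2.**

(a) [BKL26] A logconcave law has Poincaré constant at most $C\|\mathrm{Cov}\|$.

(b) [OAI26b] A logconcave law whose centered unit linear marginals are $a$-subgaussian has log-Sobolev constant at most $Ca^2$. By Otto–Villani it satisfies $W_2^2\le Ca^2\,\mathrm{KL}$.

(c) [OAI26c, LSX26] If convex bodies $K_0,K_1$ have centroid $0$, then $\{x:\langle x,v\rangle\le\sqrt{h_{K_0}(v)h_{K_1}(v)}\ \forall v\}$ has volume at least $\sqrt{|K_0||K_1|}$.

We need (c) in the following form.

**Lemma 1.** Let $\rho$ be a ridge model, and let $\nu_0,\nu_1$ have mean slacks $\bar s^0,\bar s^1$. Then
$$F_\rho\Big(\tfrac12\big(\sqrt{\bar s^0}-\sqrt{\bar s^1}\big)^2\Big)\le\tfrac12\mathrm{KL}(\nu_0\|\rho)+\tfrac12\mathrm{KL}(\nu_1\|\rho).$$

*Proof.* Approximate $V$ uniformly by a maximum of affine functions and pass to a truncated epigraph. We may thus assume that $V$ is linear.

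Let $S(b)$ be the largest entropy of a mean-zero law on $\{Ay\ge-b\}$. The body $\{(y_1,\dots,y_N):Ay_k\ge-b,\ \sum_k y_k=0\}$ has centroid $0$ by symmetry. Its log-volume is $NS(b)+o(N)$ by the local limit theorem for the maximizing law. Fact 2(c) therefore gives $2S(\sqrt{bb'})\ge S(b)+S(b')$.

Translate the maximizer for $\sqrt{\bar s^0\bar s^1}$ to the midpoint of the two means. Its slacks are at least $\frac12(\sqrt{\bar s^0}-\sqrt{\bar s^1})^2$, and its divergence from $\rho$ is at most the right side. ∎

Let $h(u)=(R+u)\log(1+u/R)-u$. Then $h(u)\le\min(u^2/R,Lu)$ for polynomial $u\ge0$. Put $w_i=\sqrt{R+s_i}$.

For $R\le P\le\kappa m$, call a ridge model *$P$-regular* if:

- each $f_i$ is $0$ or $\epsilon h$, with $1/\kappa\le\epsilon\le1$, and $1/R\le\beta\le P/m$;
- $|w(y)-w(x)|^2\le\kappa\,\mathcal D(y,x)$ for all $x,y$;
- $\rho\big(\sum_is_i\ge\kappa m(1+t/P)\big)\le e^{-t}$ for all $t\ge0$.

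**Lemma 2.** Suppose $\rho$ is $P$-regular and we can draw from a $\kappa P$-warm law with margin $P/\kappa m$. After a preprocessing that uses $\kappa$ such draws, each further draw can be turned into an exact sample of $\rho$. Both steps cost $\widetilde O(m^\omega+m^2T)$.

Fix soft walls with $a=e^{-\ell^2}$ and $a_0=a/3L$. The *pressure* $\lambda_i$ is the mean of $|\partial\Phi/\partial s_i|$ under the law proportional to $\rho e^{-\Phi}$. The vector $\lambda$ is the gradient at $0$ of the convex function $\xi\mapsto-\log\mathbb E_\rho e^{-\Phi(s-\xi)}$. At $\xi/2$ this function is at most $F_\rho(\xi/2+a)\le F_\rho(\xi)/2$. Hence
$$\lambda^\top\xi\le F_\rho(\xi),\qquad\text{and in particular}\qquad\lambda_i\bar s_i\le 1. \tag{1}$$

**Lemma 3.** Given $\kappa$ exact samples of a $P$-regular model, we can compute all the numbers $\lambda_i+1/(T\bar s_i)$ within a constant factor in $\widetilde O(m^\omega+m^2T)$ operations.

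**Outline.** We sample a sequence of regular models whose divergence $P$ from $\pi$ decreases from $\widetilde O(m)$ to $\widetilde O(\sqrt m)$. The pressures of each model determine the wall scales of the next. Large scales keep the penalty $h$ cheap, small scales keep collisions rare, and the pressures balance the two needs. At $P=\widetilde O(\sqrt m)$ the scales are good enough to remove the penalty.

## 4 Analysis of the Dynamics

Fix a ridge model, a level $q\in[L,\kappa m]$ and a time scale $\tau_0\in[1,T]$. In boosted mode we require $\tau_0=T$, $q\ge R$ and $\beta q\le\kappa R$. The hypotheses below concern $q$-typical points $x,y$.

**(H1)** One of the following holds.

- (a) We have $s(y)-s(x)=e+e'$ with $|e|^2\le\kappa\tau_0^2\mathcal D(y,x)$ and $|e'|_1\le\kappa q$. In plain mode, $e'=0$.
- (b) The mode is plain, and any two $3q$-warm laws satisfy $W_2\le\kappa\tau_0\sqrt q$. In this case put $e=s(y)-s(x)$.

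**(H2)** Let $\alpha_i=f_i'(s_i(x))(s_i(y)-s_i(x))$. Then
$$\|\alpha\|\le\kappa\theta\big(\sqrt{\mathcal D}+|e|/\tau_0\big),\qquad(\theta+\sqrt q)\sum_i|f_i'(s_i)|\le\kappa m .$$
The norm is $\ell_2$ in plain mode and $\ell_1$ in boosted mode. In boosted mode the second bound must also hold when each $s_i$ is changed by at most $1$.

**(H3)** $F^+(t\mathbf 1)\le\kappa tm$ for $0\le t\le q/\kappa m$.

**Proposition 1.** Assume (H1)–(H3).

- In boosted mode, let $a=q/\kappa'm$ with $\kappa'$ a large enough power of $L$. Polylogarithmically many runs turn a $q$-warm law with margin $a$ into a $(q/3)$-warm law with margin $0.9a$.
- In plain mode, suppose the hypotheses hold at all levels in $[L,q]$. Polylogarithmically many runs turn a $q$-warm law into an exact sample.

The expected cost is $\widetilde O(m^\omega+m^2\tau_0)$. In plain mode, (H3) is needed only for the cost.

### 4.1 Domination

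**Lemma 4.** Start the process from the measure $\mu=\rho e^{-\Phi}\otimes\mathcal N$. For polynomial $t$,
$$\mathbb E\big[e^{RB_t/4};\,(x_t,\zeta_t)\in\cdot\,\big]\le(1+e^{-L})\mu .$$
A term $\psi(s_i)$ delivers signed impulse at mean rate $-\psi'g(v)$, where $g\ge0$ is $(3/\theta)$-Lipschitz and $g(v)$ has mean $1$ under $\zeta\sim\mathcal N$.

*Proof.* Fix $u$. The flow preserves volume and $c^\top x+|\zeta|^2/2$.

Consider one term, and parametrize a line of its jumps by impulse. Along it, $\mu'=-N_iv\mu$. The flux $J$ of jumps through a point solves
$$J'=|\psi'|N_i(\theta-v)_+\,\mu-N_i\max(\theta,v)J ,$$
so $J=|\psi'|\mu$. The jumps therefore create mass at rate $-J'=-\psi'\dot s_i\mu$, which cancels the effect of transport through $e^{-\psi}$. So $\mu$ is subinvariant for the process killed on explosion or exit. Such killing is negligible, because the rates are bounded on the sets where $\mu$ lives.

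Integrating $J$ gives $\mathbb E_{\mathcal N}\,g=1$. With $r=|n_i|^2/N_i^2\le1$,
$$g(v)=(\theta-v)_+\int_0^\infty\exp\Big(-\int_0^y\max(\theta,v+rz)\,dz\Big)dy ,$$
and differentiation gives $|g'|\le1/\theta+2/\theta^3$.

For a fixed schedule of boosts, each boost multiplies the bound on the density by at most $2e^{-Ru_i/2}$ and raises $B$ by $u_i$. There are at most $e^{2L}\ll e^{R/8}$ choices for its time and wall. Summing over schedules proves the first claim. ∎

Suppose the initial law is at most $e^{2q}\mu$. A union bound over a fine time grid shows that, throughout a run, $x$ is typical and
$$B\le Cq/R,\qquad|\dot s_i|\le C\sqrt q\,N_i,\qquad\Phi\le Cq,\qquad s_i\ge a-2La_0 . \tag{2}$$
Also, every impulse is at most $L$.

### 4.2 Entropy Decay

Let the initial law be $\mu_0\le e^{2q}\mu$. Let $t$ have a density $\varpi$ with $|\varpi'|\le(L/\tau)\varpi$, where $\tau\ge e^{-L/2}$. Assume either that $\zeta_0$ is an independent Gaussian, or that the mode is plain and $\varpi(0)$ is negligible.

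Let $\nu_t$ be the law of $x_t$ at a fixed time, and $\nu^+$ the law of $x_t+\varrho G$ for $t\sim\varpi$. Let $\bar\lambda_i$ be the $\varpi$-averaged impulse rate of the soft wall and logarithm at wall $i$. Put
$$\Delta=\mathbb E\log\frac{d\mu_0}{d\mu}-\int\mathrm{KL}(\nu_t\|\rho)\,\varpi(t)\,dt .$$

**Lemma 5.** Assume (H1) and (H2), and let $\xi\ge0$ satisfy $F^+(\xi+a)\le q$. Then, for the coupling in the proof,
$$\mathrm{KL}(\nu^+\|\rho)+\tfrac12\mathbb E\mathcal D+\bar\lambda^\top\xi\le F^+(\xi+a)+\kappa\Delta+\kappa\Big(\frac1\tau+\frac1{\tau_0}\Big)\sqrt{\Delta\,\mathbb E|e|^2}+\frac{\kappa qT}\tau .$$
The last term is absent in plain mode. Under (H1b), $\mathbb E|e|^2\le\kappa\tau_0^2q$.

*Proof.* **Coordinates.** Let $Y_t$ be the vector of cumulative signed impulses. Define
$$\tilde\zeta=\zeta_0+HY_t-tAc,\qquad U=A^\top\tilde\zeta,\qquad X_t=x_0+\int_0^tU .$$
On walls never boosted, $\tilde\zeta_i=\zeta_i$. Between boosts, $\tilde\zeta_i$ and $\zeta_i/\sqrt{u_i}$ have equal increments, and each wall is boosted $O(\ell)$ times. Consequently
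$$|AU|_\infty\le LT,\qquad|U-A^\top\zeta|^2\le L^2RB,\qquad|\langle U,\dot x-U\rangle|\le L^2RB . \tag{3}$$

Let $\mathcal T$ be the Brenier map from the law of $X_t+\varrho G$, with $t\sim\varpi$, to $\rho^{\xi+a}$. Put
$$y=\mathcal T(X+\varrho G),\qquad \bar{\mathcal T}(X)=\mathbb E_G\,y,\qquad S=D\bar{\mathcal T}(X).$$
Then $0\preceq S\preceq e^{L/2}I$. In plain mode $X=x$, which gives the last claim of the lemma.

**Information.** The Donsker–Varadhan inequality and Lemma 4 give
$$\mathbb E\,\mathrm{KL}(\zeta\,|\,t,x\,\|\,\mathcal N)+R\,\mathbb EB/4\le\Delta .$$
Let $\iota$ record $u$ and, to precision $e^{-L}$, the coefficients of $x-X$ on the boosted normals. Its entropy is at most $L^2\mathbb EB\le\Delta$.

So given $(t,x,\iota)$, the momentum has mean divergence at most $2\Delta$ from $\mathcal N$. Under this conditioning $X$ is known to negligible precision, so $S$ and $y$ may be treated as independent of $\zeta$. For the same reason, the differential entropies satisfy
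$$\mathrm{Ent}(X+\varrho G)\le\mathrm{Ent}(\nu^+)+\Delta . \tag{4}$$

**Identity.** Let $\mathsf f$ be the drift of $U$. Apply Dynkin's formula to $\langle U,x-\bar{\mathcal T}(X)\rangle$ and integrate against $\varpi$. The boundary term vanishes by assumption, so
$$\mathbb E\langle\mathsf f,y-x\rangle=\mathbb E\,U^\top(I-S)U+\mathbb E\langle U,\dot x-U\rangle+\mathbb E\frac{\varpi'}\varpi\langle U,x-y\rangle . \tag{5}$$

**Left side of (5).** A soft wall exerts non-negligible force only if $s_i(x)\le a$. In that case $s_i(y)-s_i(x)\ge\xi_i$, so it contributes at least its share of $\bar\lambda^\top\xi$.

The linear term and the $f_i$ contribute their value at $x$ minus their value at $y$, plus $\mathcal D-\sum_i(g-1)\alpha_i$. As a function of $\zeta$, the last sum has Gaussian mean zero and Lipschitz constant at most
$$\frac3\theta\min\Big(|\alpha|_1,\ \sqrt{\max u}\,|\alpha|_2\Big).$$
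Fact 1(d) and (H2) bound its mean by $\frac12\mathbb E\mathcal D+\kappa\Delta+\kappa\sqrt{\Delta\mathbb E|e|^2}/\tau_0$.

For the logarithms, put
$$d_i=\frac{s_i(y)-\xi_i-s_i(x)}{s_i(x)+\varsigma_i},\qquad \bar d_i=\min(d_i,2L).$$
Besides their share of $\bar\lambda^\top\xi$, they contribute at least $\beta\sum_ig\,\bar d_i$. Since $\log(1+d_i)\le L$, we have $\bar d_i\ge\log(1+d_i)+\bar d_i^{\,2}/8L$. Replacing $g$ by $1$ costs at most $C\beta\sqrt{\Delta\,\mathbb E[\max u\,|\bar d|^2]}$. Because $\beta\max u\le\kappa$, the quadratic gain absorbs this up to $\kappa\Delta$.

Let $V^{\xi+a}$ be the potential of $\rho^{\xi+a}$. Up to the errors just listed, the left side of (5) is at least
$$\mathbb EV(x)-\mathbb EV^{\xi+a}(y)+\tfrac12\mathbb E\mathcal D+\bar\lambda^\top\xi .$$

**Right side of (5).** Let $M=I-\min(S,L)$, with the minimum taken spectrally. Then $I-S\preceq M$, and checking each eigenvalue gives
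$$\mathrm{tr}M\le-\log\det S-\|M\|_F^2/L^2 .$$
With $Z=A^\top\zeta$,
$$U^\top MU\le Z^\top(M+M^2/L^4)Z+2L^4|U-Z|^2 .$$
Fact 1(d) with $t=L^3$, together with (3), bounds the mean of this by $-\mathbb E\log\det S+\kappa\Delta$. By concavity of $\log\det$ and the Monge–Ampère equation,
$$\mathbb E\log\det S\ge\mathrm{Ent}(\rho^{\xi+a})-\mathrm{Ent}(X+\varrho G).$$

The second term of (5) is at most $\kappa\Delta$ by (3). For the third, write $y-x=A^\top(e+e')$. Fact 1(d) and (3) bound the part with $e$ by $\kappa\sqrt{\Delta\mathbb E|e|^2}/\tau$, and the part with $e'$ by $\kappa qT/\tau$.

Combining these bounds with (4) proves the lemma. ∎

### 4.3 Proof of Proposition 1

**Mixing.** If a run starts from $\nu$ with margin $a$, then $\Phi$ is initially negligible. Hence $\Delta\le\mathrm{KL}(\nu\|\rho)-\mathrm{KL}(\nu^+\|\rho)$.

We keep this margin condition from run to run as follows. In boosted mode we lower $a$ by $3La_0$ after each run, with $a_0=a/\kappa$. In plain mode we keep fixed soft walls with negligible $a$, and before each run we contract by a negligible amount towards an interior point.

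Let $\delta\ge1/\kappa$ satisfy $F^+(a\mathbf 1)\le\delta q$, and take $\tau=\kappa\tau_0/\delta$. Lemma 5 with $\xi=0$ gives
$$\mathrm{KL}(\nu^+\|\rho)\le2\delta q+\frac\kappa\delta\big[\mathrm{KL}(\nu\|\rho)-\mathrm{KL}(\nu^+\|\rho)\big].$$
Runs preserve warmness by Lemma 4. So a block of polylogarithmically many runs brings every $2q$-warm law to divergence at most $3\delta q$.

Take $\delta=10^{-3}$. After a block, at least half of the mass has density at most $e^{q/4}$ relative to $\rho$. Apply the same reasoning to the renormalized remainder. After $L$ blocks the remainder is negligible, and the law is $(q/3)$-warm.

In plain mode, iterate down to $q=L$ and then take $\delta=10^{-3}/L$. A block now sends every $2L$-warm law to within total variation $1/4$ of $\rho$. Applied to the positive and negative parts of $\nu-\rho$, this halves the distance in each block until it is negligible.

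**Number of jumps.** Apply Lemma 5 and (H3) with $\xi=(q/\kappa m)\mathbf 1$. This gives $\sum_i\bar\lambda_i\le\kappa m$. A jump with $\theta=1$ has mean impulse at least $c_0/N_i$, and (H2) bounds the rates of the $f_i$.

So a run has, in expectation, total impulse $\widetilde O(m\tau)$ and $\widetilde O(m\tau)$ jumps at walls with $N_i^2\le2$. It has $\widetilde O(m\tau\sqrt{1+q/R})$ jumps in all.

**Plain simulation.** A jump updates $\dot s$ by one column of $H$. Between jumps each slack is quadratic in time. For the explicit terms used here, the next firing time is drawn with $\kappa$ operations, by thinning on the intervals where the rate varies by a constant factor. Each jump thus costs $\widetilde O(m)$.

**Boosted simulation.** Let $\mathcal S$ contain the boosted walls and those with $N_i^2>2$. Since $\sum_i(|n_i|^2-H_{ii})\le B$,
$$|\mathcal S|\le2B\le D:=Cq/R,\qquad D\le\kappa\sqrt q .$$

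We store $H\zeta_0+HY-tAc$, leaving out *pending* impulses on $\mathcal S$. Impulses outside $\mathcal S$ are entered at once. A pending impulse is entered when it reaches $T/\sqrt D\ge1/\kappa$. This takes $\widetilde O(m\tau)$ column updates in total.

The pending vector has norm at most $T$. So every $\zeta_i/\sqrt{u_i}$ is known within $T$, and we boost when the estimate reaches $3T$.

The vector $\dot s$ equals the stored vector plus $H$ times a vector supported on $\mathcal S$. We keep the time integrals of both. Any single $s_i$ or $\dot s_i$ then costs $O(D)$.

For $i,j\in\mathcal S$ we keep $s_i$, $\dot s_i$ and $\langle n_i,n_j\rangle$ explicitly. A jump in $\mathcal S$ costs $\widetilde O(D)$, for a total of $\widetilde O(m\tau D^{3/2})$. Any other jump, boost or insertion into $\mathcal S$ costs $\widetilde O(m+D^2)=\widetilde O(m)$.

We evaluate the remaining walls once every $a_0/C\sqrt q=\sqrt q/\kappa m$ units of time. This costs $\widetilde O(m^2D/\sqrt q)$ per unit time. By (2), their slacks move by at most $a_0$ between evaluations, so we have upper bounds on their rates and can thin. Per unit time there are $\widetilde O(m\sqrt q)$ proposals for soft walls, $\widetilde O(m^2/\sqrt q)$ for logarithms and $\widetilde O(m)$ for the $f_i$. Each proposal costs $\widetilde O(D)$.

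Every item is $\widetilde O(m^2\tau)$. ∎

## 5 Proofs of Main Results

Each preprocessing step stores a scaling. A fresh sample at any stage is obtained by replaying the stored kernels from the beginning. Costs therefore add across stages, up to a factor $\kappa$.

### 5.1 Sampling Regular Models

*Proof of Lemma 2.* Fact 1(c) and Marton's argument give Gaussian concentration for $w$, with variance proxy $\kappa$. Put $E_i=(|w_i-\mathrm{med}\,w_i|-\kappa)_+$. The vector $E$ vanishes with probability at least $1/2$. Hence $|E|^2\le\kappa q$ at $q$-typical points.

We proceed in stages that halve $q$. While $q\ge\beta L^3m$ we omit the logarithms. Restoring them changes the warmness by at most $\beta L^2m$. Thus $\beta q\le\kappa R$ whenever they are present.

At level $q$, draw a pilot point $x^0$ from the current law, and divide wall $i$ by
$$r_i=w_i(x^0)/T\le1+s_i(x^0).$$
In the formulas below, $s_i$ denotes the slack before this rescaling.

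*(H1a).* The rescaled difference of slacks is $(w_i(y)^2-w_i(x)^2)/r_i$. If both $w_i(x)$ and $w_i(y)$ are at most $3w_i(x^0)$, it is at most $6T|w_i(y)-w_i(x)|$ in absolute value, and we put it in $e$. Otherwise it is at most $C(E_i(x)+E_i(y)+E_i(x^0))^2$, and we put it in $e'$.

Once $q\le R$, all typical points satisfy $w_i\le\kappa w_i(x^0)$. We then keep the scaling, take $e'=0$ and use plain mode.

*(H2).* Take $\theta=R$. Since $h'(s)\le Ls/(R+s)$, Cauchy–Schwarz gives
$$|\alpha|_1^2\le\kappa\,\mathcal D\sum_i\big(s_i(x)+s_i(y)\big)\le\kappa m\,\mathcal D .$$
Also,
$$\sum_ir_ih'(s_i+r_i)\le\frac\kappa R\sum_i\big(1+s_i+s_i(x^0)\big)\le\frac{\kappa m}R .$$

*(H3).* Before rescaling, the given start shows that $F^+((P/\kappa m)\mathbf 1)\le\kappa P$. Convexity handles smaller margins. The map $x\mapsto(1-t)x+tx^0$ adds $ts(x^0)$ to the slacks, and by Fact 1(b) it costs at most $\kappa tm$ in warmness. This gives (H3) after rescaling.

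The same map, applied to the current sample, supplies the margin needed after rescaling. Now apply Proposition 1. ∎

### 5.2 Estimating Pressures

*Proof of Lemma 3.* The samples give every $\bar s_i$ within a factor $2$. For $k=1,2,4,\dots$ up to $T$ we compute $\hat\lambda_i\asymp\lambda_i+1/(k\bar s_i)$. The case $k=1$ follows from (1).

To double $k$, multiply wall $i$ by $\hat\lambda_i$. Use plain mode with $\tau_0=T/k$, $q=L$ and $\theta=1$, and keep the soft walls that define $\lambda$.

**Mixing.** Condition $\rho$ on a halfspace of measure $1/2$, and let $\delta_i$ be the change in $\bar s_i$. Lemma 1 and (1) give $\sum_i\lambda_i^2\delta_i^2\le C$. Fact 1(c), applied to the logarithms, and Cauchy–Schwarz give $\sum_i\delta_i^2/\bar s_i^2\le C/\beta\le CR$.

So the covariance has norm $O(\tau_0^2)$ in the new coordinates. Fact 2(a) gives exponential concentration, and Strassen's coupling theorem then gives (H1b).

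For (H2), move the tangent of each $f_i$ at an exact sample into the linear term. At typical points we then have $|f_i'|\le\kappa/w_i$ in the original units. Hence $|\alpha|_2^2\le\kappa\mathcal D$, and in the new units
$$\sum_i|f_i'|\le\kappa k\sum_i\bar s_i/T\le\kappa m .$$

By Proposition 1, $\kappa$ runs mix every $L$-warm law. We execute them only from an exact sample. The expected jump rate is then at most
$$\kappa m+\kappa\sum_i\big(\lambda_i/\hat\lambda_i+\beta k\big)=\widetilde O(m).$$

**A bounded estimator.** Let $Z$ be the impulse of soft wall $i$ during a stationary trajectory of length $\tau_0$. Then $W=\bar s_iZ/\tau_0$ has mean $\lambda_i\bar s_i$. We claim that $\mathbb EW^2\le\kappa\,\mathbb EW$, unless $\lambda_i$ is negligible.

Cut time into slots of length $e^{-L/2}$, and truncate the impulse of each slot at $L$. This changes the mean negligibly. Weight the state at the end of a slot by that slot's impulse. The resulting law is at most $e^{L}\mu$.

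Apply Lemma 5 to this law, with $\xi=\bar s_ie_i/2$ and $\varpi\propto e^{-L|t-\tau|/\tau}$. The expected impulse in $[\tau,(1+1/L)\tau]$ is then at most $\kappa\tau_0/\bar s_i$. The interval $[e^{-L/2},\tau_0]$ is covered by $O(L^2)$ such windows. Expanding $Z^2$ over pairs of slots, and using $\bar s_i\le C$ in the new units, proves the claim.

Truncating $W$ at a suitable $\kappa$ therefore keeps half of its mean.

**Averaging.** From one exact sample, start $\kappa k$ conditionally independent copies. Let each copy mix, and then record the truncated values of $W$ for all walls.

Conditioning the start on a non-negligible event leaves it $L$-warm. So, given the start, the mean of each recorded value is its stationary mean, up to negligible error. Chernoff's bound now gives the estimates for $2k$. The cost is $\widetilde O(m^\omega+k\cdot m^2T/k)$. ∎

### 5.3 Learning the Scales

We return to the law $\pi$ of Theorem 1 and write $F=F_\pi$. Let $c_*=\min_Kc^\top x$. For now, assume that we know a *central point* $z$, meaning that
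$$c^\top z\le c_*+Cm,\qquad\sum_j\frac{s_j(y)}{s_j(z)}\le C(m+c^\top y-c_*)\quad\text{for all }y\in K. \tag{6}$$

Let $\mathcal Z_q$ be the set of means of laws with $\mathrm{KL}(\cdot\|\pi)\le q$. Each such mean is attained by a logconcave law within the same divergence, namely an exponential tilt.

**The model of one round.** Let $\varphi$ be the piecewise linear interpolation of $(2^{\ell-u}-2^{-\ell})_+$ at the integers $u\ge0$, extended convexly to $u<0$. A round has parameters $\eta$ and $\chi\in\mathbb R^m_{>0}$. Put
$$P=L^6\eta m,\qquad\sigma=\chi/\eta,\qquad\beta=\min(\eta,1/T),$$
$$\Psi=\sum_j\varphi(s_j/\chi_j),\qquad\Pi=\sum_j\big[h(s_j/\sigma_j)+\eta s_j/\sigma_j\big],\qquad\pi_\chi\propto\pi e^{-\Psi}.$$

We maintain three conditions.

- **(I1)** $\mathcal C:=-\log\mathbb E_\pi e^{-\Psi}\le P$.
- **(I2)** $\mathbb E_\nu\Pi\le L^CP$ for every logconcave $\nu$ with $\mathrm{KL}(\nu\|\pi)\le P$.
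- **(I3)** We can draw from a law that is $2P$-warm for $\pi$ and on which $\Psi+\epsilon\Pi\le\kappa P$.

The exponent in (I2) is absolute, and $\epsilon=1/\kappa$ is chosen after it. We begin with $\eta=1$ and $\chi=s(z)/4\ell$. Then (I1) follows by contracting towards $z$, and (I2) follows from (6). For (I3), use a small ball around $z$.

Introduce variables $t_j$ with $\varphi(s_j/\chi_j)\le t_j\le2^{\ell+1}$. Each affine piece $i$ of this lower bound, written $i\sim j$, is a wall with slack
$$\tilde s_i=t_j+\gamma_i(s_j-v_i),\qquad\gamma_i\ge0,\quad0\le v_i\le2\ell\chi_j .$$
Divide this wall by $1+\gamma_i\sigma_j$, the original wall by $\sigma_j$, and the upper wall by $2^\ell$. Define
$$\rho\propto\pi(x)\,e^{-\sum_jt_j-\mathcal E},\qquad\mathcal E=\epsilon\Pi+\epsilon\sum_jh(t_j)+\beta\sum_{\text{walls}}\big(L-\log(\text{slack}+\varsigma)\big)\ge0 .$$

Lift $\pi_\chi$ by adding independent standard exponentials to the lower bounds on the $t_j$. We have $\mathbb E_{\pi_\chi}\Psi\le P$. For small $\epsilon$, (I2) then gives $\mathbb E\mathcal E\le P/L^3$. By Jensen's inequality, the $x$-marginal of $\rho$ satisfies
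$$\rho_x\le e^{P/L^3}e^{-\epsilon\Pi}\,\pi_\chi . \tag{7}$$

The model is $P$-regular. The Bregman divergence of $h$ dominates the squared difference of $\sqrt{R+u}$. For a piece, $w_i^2$ is a convex combination of $R+s_j/\sigma_j$ and $R+t_j$, minus at most $2\ell$. So $w_i$ is a $2$-Lipschitz function of their square roots, and the upper wall is similar. The tail bound follows from the linear parts of $\Pi$ and of the potential.

Take $x$ from (I3) and put $t_j=\varphi(s_j/\chi_j-1)+\eta+\mathrm{Exp}(1)$. This law is $\kappa P$-warm and has margin $\eta$. So Lemmas 2 and 3 apply.

**The update.** Let $\Lambda_j=\sum_{i\sim j}\gamma_i\lambda_i$ and $\hat\Lambda_j=\sum_{i\sim j}\gamma_i\hat\lambda_i$, with pressures taken for the unscaled slacks. *We halve $\chi_j$ whenever $\hat\Lambda_j\chi_j\ge\eta$, and we replace $\eta$ by $(1-1/L)\eta$.* The last round is the last one with $\eta\ge1/R$, so there are at most $L^2$ rounds.

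**Lemma 6.** Let $\bar s_j=\mathbb E_\rho s_j$ and $\mu_j=\min(\Lambda_j,\eta/\chi_j)$. Then
$$\mathbb E_\rho\varphi(s_j/\chi_j)\le C\Lambda_j\chi_j+2^{2-\ell},\qquad \hat\Lambda_j\le C\Lambda_j+\frac{C\ell^2}{T\bar s_j},\qquad\mu_j\bar s_j\le C\ell . \tag{8}$$
For $q\ge P$ and $y\in\mathcal Z_q$, the ratios $d_j=s_j(y)/\bar s_j$ satisfy
$$\max_jd_j\le Lq,\qquad\sum_jd_j\le Lq/\beta,\qquad\sum_j\mathrm{Hub}\big(\mu_j(s_j(y)-\bar s_j)\big)\le L^2q . \tag{9}$$

*Proof.* Given $x$, the excess of $t_j$ over its lower bound is close to a standard exponential. Integration by parts in $t_j$ shows that the lower walls carry total pressure at least $1/2$. Only the active piece and its neighbors can carry it. Their slopes are comparable to $\varphi/\chi_j$, unless $\varphi\le2^{2-\ell}$. This proves the first bound in (8).

We always have $\mathbb E\tilde s_i\ge\max(c_0,\gamma_i(\bar s_j-2\ell\chi_j))$. With (1), this proves the third bound.

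For the second bound, first suppose that $\gamma_i\chi_j\ge1$ and that piece $i$ or a neighbor is active with probability at least $1/2$. Then $\Lambda_j\ge c_0\gamma_i$, so $\gamma_i/\mathbb E\tilde s_i\le C\Lambda_j$. In all other cases $\mathbb E\tilde s_i\ge c_0\gamma_i\chi_j$, and hence $\gamma_i/\mathbb E\tilde s_i\le C\ell/\bar s_j$. Sum over the pieces.

For (9), let $\nu$ be logconcave with $\mathrm{KL}(\nu\|\pi)\le P$. Let $(X,Y)$ be the Brenier coupling of $\pi_\chi$ and $\nu$. With $\delta=1/2\ell$, put
$$Z=(1-\delta)X+\delta Y,\qquad t_j=\varphi\big((1-\delta)s_j(X)/\chi_j\big)+\mathrm{Exp}(1).$$
We have $\varphi((1-\delta)u)\le2\varphi(u)+2^{1-\ell}$. By Fact 1(c) and (I2), the law of $(Z,t)$ has divergence at most $4P$ from $\rho$. Moreover,
$$s_j(Z)\ge\delta s_j(Y),\qquad \tilde s_i\ge\delta\gamma_is_j(Y).$$

The exponential tail of $s_j$ under $\rho$ now gives $\delta d_j\le CP$.

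Couple $\rho$ with the law of $(Z,t)$ as in Fact 1(c), and let $r_j$ be the ratio of the new value of $s_j+\varsigma$ to the old one. Then $\beta\sum_j\mathbb E(r_j/2-1)\le4P$. Cauchy–Schwarz gives
$$\mathbb Er_j\ge\frac{\big(\mathbb E\sqrt{s_j(Z)}\big)^2}{2\bar s_j}\ge c_0\delta d_j .$$
This proves the first two bounds of (9) for $q=P$. Mixing with $\pi$ extends them to larger $q$.

Finally, take $\nu=\pi(\cdot\,|\,s\ge\xi)$ with $F(\xi)\le P$. Then (1) gives $\delta\Lambda^\top\xi\le4P$. By convexity, $\Lambda^\top\xi\le C\ell(F(\xi)+P)$ for all $\xi\ge0$. Lemma 1 for $\pi$ then yields
$$\sum_j\Lambda_j\big(\sqrt{s_j(y)}-\sqrt{\bar s_j}\big)^2\le C\ell q .$$
Conclude with $\mathrm{Hub}(a-b)\le C(1+b)(\sqrt a-\sqrt b)^2$. ∎

**(I3) persists.** This follows from (7), because $\Psi$ decreases and $\Pi$ grows by at most a constant factor.

**(I1) persists.** We may assume $\mathcal C\ge P/2$. The function $u\mapsto-\log\mathbb E_\pi e^{-\Psi(s-u\chi)}$ is convex and vanishes at $u=-2\ell$. So it increases by at least $\mathcal C/2\ell$ between $0$ and $1$. Since $\Psi(s-\chi)\le2\Psi(s)+1$, we get
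$$\mathbb E_{\pi_\chi}e^{-\Psi}\le e^{1-\mathcal C/2\ell}.$$
By (7), $\mathbb E_\rho\Psi\ge P/5\ell$.

By (8), the walls that are not halved contribute at most $C\eta m$ to this mean. The others lose at least half of their contribution, since $s\ge\chi$ under $\rho$. Using $\rho_x$ in the Gibbs variational principle,
$$\mathcal C_{\rm new}\le P+P/L^3-\tfrac12\big(P/5\ell-C\eta m\big)\le(1-1/L)P .$$

**(I2) persists.** Suppose wall $j$ was last halved in round $r$. By (8),
$$\frac1{\sigma_j}\le L\,\frac P{P_r}\max\Big(\mu_j^r,\frac1{T\bar s_j^r}\Big). \tag{10}$$
Call the wall *loose* if the second entry is larger and $\eta_r\le1/T$.

For the other walls there are numbers $o_j\in[0,L^2]$ such that
$$\sum_{j\text{ not loose}}\mathrm{Hub}\big(s_j(y)/\sigma_j-o_j\big)\le L^Cq\qquad(q\ge P,\ y\in\mathcal Z_q). \tag{11}$$
To see this, apply (9) in round $r$ at level $\max(q,P_r)$, and sum over rounds. There are three cases.

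- If the first entry in (10) is larger, take $o_j=\bar s_j^r/\sigma_j$ and use the third bound of (9).
- If the second entry is larger and $\eta_r>1/T$, take $o_j=0$ and use the second bound with $\beta_r=1/T$.
- If the wall was never halved, take $o_j=0$ and use (6).

For the loose walls of round $r$ we have $P_r/\beta_r=L^6m$. The first two bounds of (9) give, for $y\in\mathcal Z_P$,
$$\frac1R\sum\frac{s_j(y)^2}{\sigma_j^2}\le L^C\frac{P^2}{P_r^2}\cdot\frac{mP_r}{T^2R}\le L^CP,\qquad\sum\frac{s_j(y)}{\sigma_j}\le L^Cm .$$
These bounds, (11), Fact 1(a) and $m/R\le P$ prove (I2).

### 5.4 Removing the Penalty

Fix the parameters of the last round. Now $\eta\asymp1/R$ and $P\le\kappa R$.

We keep a list $\mathcal Y\subset\mathcal Z_{2P}$ of means, starting with the mean of $\rho_x$. Let $z_j$ estimate $\max_{y\in\mathcal Y}s_j(y)$, and let $\hat s_j^r$ estimate $\bar s_j^r$, both within a factor $2$. Define
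$$\sigma_j^*=\sigma_j+z_j+Tz_j\,\mathbf 1\{z_j\ge L\hat s_j^r\text{ for some }r\text{ with }\eta_r\le1/T\},$$
$$p_j=\frac{(s_j-Lz_j)_+}{\sigma_j^*},\qquad\pi^*\propto\pi\,e^{-\epsilon'|p|^2/R}.$$
By (10), every loose wall has $\sigma_j^*\ge Tz_j/L^C$.

**The cost of the penalty.** Let $\nu$ be logconcave with mean $y\in\mathcal Z_q$, where $q\ge P$. Put $M_\nu=\max_js_j(y)/z_j$, which is at most $2Lq$ by (9). We claim that
$$\mathbb E_\nu|p|^2\le L^CM_\nu\,q . \tag{12}$$
Walls with $s_j(y)\le\sqrt Lz_j$ contribute negligibly. Each other wall contributes at most $C(s_j(y)/\sigma_j^*)^2$. For loose walls, the sum is at most $L^CM_\nu\sum_jd_j/T^2$, and (9) applies. For the rest, each term is at most $CM_\nu\mathrm{Hub}((s_j(y)-\bar s_j)/\sigma_j)$, and (11) applies.

Choose $\epsilon'=1/\kappa$ so that the penalty has mean at most $M_\pi/L^2$ under $\pi$. Then $\pi^*\le e^P\pi$ and $\mathrm{KL}(\pi\|\pi^*)\le M_\pi/L^2$.

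By Fact 1(a), adding the mean of $\pi^*$ to $\mathcal Y$ reduces $M_\pi$ to at most $C(1+M_\pi/L^2)$. After $O(\ell)$ such steps, $M_\pi\le\sqrt L$. Then $\pi^*$ is negligibly close to $\pi$.

**Sampling $\pi^*$.** Divide wall $j$ by $\sigma_j^*$ and use plain mode with $\tau_0=\theta=T$. The law $\rho_x$ is a $2P$-warm start, because $p=0$ on it.

*(H1b).* Let $\mathrm{KL}(\nu\|\pi^*)=k$, and let $\delta$ be the change in the scaled mean slacks. By Fact 1(c), some coupling has $\mathbb E|p(y)-p(x)|^2\le Rk/\epsilon'$. So the coordinates with $|\delta_j|>2Lz_j/\sigma_j^*$ contribute at most $\kappa Rk$ to $|\delta|^2$.

Among the remaining coordinates, the loose ones contribute at most $\kappa m/T^2$. The others have $|\delta_j|\le2L$ and contribute at most $\kappa(k+P)$, by (11). Thus
$$|\delta|^2\le\kappa R(k+1).$$
Taking $\nu$ to be $\pi^*$ conditioned on a halfspace shows that $\pi^*$ is $\kappa T$-subgaussian. Fact 2(b) gives (H1b) at every level.

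*(H2).* Typical points have $|p|^2\le\kappa RP$. So the vector $(f_j')$ has Euclidean norm at most $\kappa$, which gives both bounds.

*(H3).* Each of the three parts of $\eta\sigma^*$, divided by $\kappa$, has $F\le\kappa P$.

- For $\eta\sigma=\chi$ this follows from (I1).
- For $\eta z$, contract towards the points of $\mathcal Y$.
- The third part is at most $C\eta T\sum_{y,r}(\sqrt{s(y)}-\sqrt{\bar s^r})^2$. By Lemma 1, half of each summand has $F\le2P_r\le\kappa m/T$. Since $\eta T\asymp1/T$, convexity gives the claim.

Condition $\pi$ on the margin $\eta\sigma^*/\kappa$. By (12), the penalty then has mean at most $\kappa P^2/R\le\kappa P$. So the same bound holds for $\pi^*$, and convexity gives (H3).

Proposition 1 applies. This proves Theorem 1 when a central point is known.

### 5.5 Finding a Central Point

Suppose $z$ satisfies (6) with some constant. Then $(z,s(z)/2)$ is central for the polytope $\{(x,t):0\le t\le s(x)\}$. So we can sample the law proportional to $e^{-c^\top x}\prod_js_j$ on $K$.

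Let $\bar x$ be its mean. Integration by parts gives, for every $y\in K$,
$$\sum_js_j(y)\,\mathbb E(1/s_j)=n+m+c^\top(y-\bar x).$$
Since $\mathbb E(1/s_j)\ge1/s_j(\bar x)$, the average of $L$ samples satisfies (6) with an absolute constant. We can therefore reset the constant in (6) whenever we wish.

Begin with $c=0$ and with $K$ intersected with a tiny cube around $x_0$. There $x_0$ is central. Double the cube until it contains $K$. Then start from a tiny multiple of $c$ and double it until it equals $c$. Each doubling increases the constant in (6) by at most a fixed factor, and we reset it. There are $O(\ell)$ doublings. This completes the proof of Theorem 1. ∎

### 5.6 Truncated Gaussians

*Proof of Theorem 2.* We first write a Gaussian factor as the volume of a polytope.

Let $\psi(u)=\sum_{j\le L}\psi_ju^j$ be the Taylor polynomial of $e^{-u^2/100}$. Its error on $[0,1]$ is negligible. Its Bernstein coefficients $b_k=\sum_j\psi_j\binom kj/\binom Lj$ are positive, and
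$$b_{k+2}-2b_{k+1}+b_k\le\frac{2\psi_2+\sum_{j\ge4}j^2|\psi_j|}{L(L-1)}<0 .$$
So the ratios $r_k=b_k/b_{k-1}$ decrease.

Let $Q(u)=(1-u)\,\mathrm{conv}(0,e_k)+u\,\mathrm{conv}(0,r_ke_k)\subset\mathbb R^L$. The mixed volumes of these two simplices are $r_1\cdots r_k/L!$ [She60]. Hence $|Q(u)|=\psi(u)/L!$. Comparing support functions gives
$$Q(u)=\Big\{y\ge0:\ \sum_k\min(1,r_i/r_k)\,y_k\le1-u+ur_i\ \text{ for all }i\le L\Big\}.$$
These constraints are linear in $(u,y)$. With $200L^4$ copies and a linear potential, we realize a standard Gaussian weight on $[-L^2,L^2]$ with negligible error.

Whiten the Gaussian, and pad the dimension to a power of two. Let $\pi_t\propto\mathbf 1_Ke^{-t|x-\mu|^2/2}$. All these laws have the same mode. By Fact 1(b), a sample of $\pi_t$ lies within $C\sqrt{nL/t}$ of it.

Let $z$ be a sample of $\pi_{t/2}$. At the first value $t\asymp\Gamma^{-2}$, let $z$ be the center of the given ball. In a randomized Hadamard basis, $\pi_t$ puts all but negligible mass on the cube of half-width $L^2/\sqrt t$ around $z$.

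On this cube, the construction above makes $\pi_t$ a marginal of a log-linear law on a polytope with $\widetilde O(m)$ constraints. Moving $z$ slightly towards the given ball yields an interior point. Apply Theorem 1, and double $t$ until $t=1$. ∎

## 6 Discussions

The result is asymptotic and is stated in the real arithmetic model. The hidden powers of logarithms are large, and we have not analyzed finite precision.

The exponent $9/4$ comes from $T=m^{1/4}$, and its agreement with the present bound on $\omega$ is a coincidence. If $\omega<9/4$, it remains open whether $m^{\omega+o(1)}$ operations suffice. The obstacle in our proof is the accuracy $1/T$ to which small pressures are estimated.

Our bound also depends only on $m$. For tall or sparse constraint matrices, matching the running time of linear programming is still open.
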